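# On hulls of real algebraic manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The polynomial convex hull $p(K)$ of a compact set $K\subset\mathbb C^n$ consists of the points at which no polynomial exceeds in modulus its maximum on $K$. By the maximum principle it contains every bounded complex variety with boundary in $K$. A classical problem is to decide for which sets $K$ the hull is explained by complex varieties. The least one can ask is that a non-trivial hull, $p(K)\ne K$, contain an *analytic disc*, that is, a non-constant holomorphic image of the unit disc.

For real-analytic curves the answer is affirmative, by a theorem of J. Wermer [21]. In higher dimension few hulls are known explicitly. W. Kaup and D. Zaitsev [12] determined the polynomial and the rational hull of the Shilov boundary of every bounded symmetric domain. These boundaries are real algebraic manifolds. Their hulls have corners, but are still finite unions of real-analytic CR-manifolds, with a complex or Levi flat top stratum. It is natural to ask how much of this is due to symmetry, and how much holds for every real algebraic manifold.

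For general compact sets, hulls without analytic discs were found by G. Stolzenberg [18] and Wermer [22], and inside the torus by H. Alexander [2]. B. Cole, S. Ghosh and A. Izzo [7] excluded also two weaker forms of analytic structure, non-trivial Gleason parts and bounded point derivations. Smooth manifolds whose non-trivial hulls contain no discs are constructed in [4], [10], [11], [3]. Those constructions start from a wild compact set and use that it is the zero set of a smooth function.

There are also positive results. Hulls of closed totally real $n$-manifolds in $\mathbb C^n$ contain discs [1]. On a polynomially convex compact real-analytic variety, the polynomials are dense in the continuous functions [19]. Izzo and E. L. Stout [11] conjectured that the hull of a compact real-analytic submanifold, if non-trivial, contains an analytic disc.

We show that analytic structure can be absent even when the manifold is given by polynomial equations. Our main result (Theorem 6.1) is:

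*For every $d\ge34$ there is a nonsingular real algebraic submanifold $M\subset\mathbb C^{d+1}$, diffeomorphic to the $d$-sphere, whose polynomial and rational hulls coincide, are strictly larger than $M$, and contain no analytic disc. In fact, every Gleason part of the hull is finite.*

So the conjecture fails already in the algebraic category. If polynomial inequalities are admitted, we obtain a compact semialgebraic set in $\mathbb C^{10}$ whose non-trivial hull has only one-point Gleason parts and no non-zero bounded point derivation (Theorem 5.5).

The difficulty is that hulls without discs are built by infinitely many successive choices, while an algebraic set has only finitely many coefficients. A simple example shows how infinite complexity can enter. Map the unit disc conformally onto the upper half plane, with coordinate $\xi$. For real $\omega$, the function $\xi^{-i\omega}$ has constant modulus on each of the two half axes. It is determined by these two constants, one interior value, and the fact that it and its reciprocal are bounded. These are semialgebraic data. Nevertheless its boundary values $e^{i\omega s}$, $\xi=e^{-s}$, oscillate infinitely often, and along a sparse sequence of integers $s$ they read off the digits of $\omega$. With four such functions we cut a prescribed sequence of holes into a cylinder. The holes accumulate over a single point of the circle, and the main analytic step is to show that they still control the whole hull.

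Several ingredients are borrowed. Iterated square roots go back to [22], and curves with boundary in a totally real surface were used for this purpose in [2]. That square roots destroy Gleason parts and derivations is Cole's idea [6]; we apply it to inner approximants of the kind used in [17]. The passage from a set to a manifold through the level sets of a real function follows [10], [11]. The wildness of semialgebraic geometry in the presence of two logarithmic spirals is known in model theory, compare P. Hieronymi [9].

Section 2 collects facts on hulls. In section 3 we prove a uniqueness theorem for hulls of subsets of a cylinder, and in section 4 we use it to construct the holes. Section 5 encodes the holes in a semialgebraic set, and section 6 passes to algebraic manifolds.

**Notation.** $\mathbb T$ is the unit circle. $\mathcal P(K)$ is the closure of the holomorphic polynomials in the supremum norm $\|\cdot\|_K$, and its elements are regarded as functions on $p(K)$. The rational hull $r(K)\subset p(K)$ is the set of all $a$ such that every polynomial vanishing at $a$ has a zero on $K$. The terms *real algebraic* and *semialgebraic* refer to polynomials in the real coordinates of $\mathbb C^n$, with arbitrary real coefficients. For $x\in\mathbb R$ we write $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$.

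## 2. Preliminaries

For the standard facts in this section see [8], [20]. For $a,b\in p(K)$ put
$$c_K(a,b):=\sup\{|f(b)|: f\in\mathcal P(K),\ \|f\|_K\le1,\ f(a)=0\}.$$
The relation $c_K(a,b)<1$ is an equivalence relation, and its classes are the *Gleason parts*. By the Schwarz lemma, every analytic disc in $p(K)$ lies in one part. A polynomial map taking $K$ into $L$ takes each part of $p(K)$ into a part of $p(L)$.

A *bounded point derivation* at $a$ is a continuous linear form $D$ on $\mathcal P(K)$ with $D(fg)=f(a)Dg+g(a)Df$. If $K$ lies in a totally real affine subspace, then $\mathcal P(K)=C(K)$. In that case $p(K)=K$, all parts are points and all bounded point derivations vanish.

Hulls are upper semicontinuous: if every neighbourhood of $K$ contains almost all the compact sets $K_j$, then every neighbourhood of $p(K)$ contains almost all $p(K_j)$.

We need two deeper results. The first is Rossi's local maximum principle [16]. The second is a special case of a theorem of O'Farrell, Preskenis and Walsh [15], combined with the Oka–Weil theorem.

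**2.1 Theorem.** *Let $C\subset p(K)$ be compact and let $f$ be holomorphic near $C$. Then $|f|$ attains its maximum over $C$ on $C\cap K$ or on the boundary of $C$ relative to $p(K)$.*

**2.2 Theorem.** *Let $K=p(K)$, and let $K_0\subset K$ be a closed set such that $K\setminus K_0$ lies in a smooth totally real submanifold of $\mathbb C^n$. Then every continuous function on $K$ that is constant on $K_0$ belongs to $\mathcal P(K)$.*

The following lemma allows us to discard irrelevant portions of $K$.

**2.3 Lemma.** *Let $L\subset K$ be compact and let $S\subset p(K)$. Suppose that for all $a,b\in S$, every $\varepsilon>0$ and every neighbourhood $N$ of $L$ there is $\chi\in\mathcal P(K)$ with*
$$\|\chi\|_K\le1,\qquad |\chi|\le\varepsilon\ \text{ on } K\setminus N,\qquad |\chi(a)|,|\chi(b)|\ge1-\varepsilon .$$
*Then $S\subset p(L)$, and $c_K=c_L$ on $S\times S$. Every bounded point derivation of $\mathcal P(K)$ at a point of $S$ agrees on the polynomials with one of $\mathcal P(L)$.*

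**Proof.** Let $f$ be a polynomial with $\|f\|_L<1$ and put $N:=\{|f|<1\}$. For small $\varepsilon$ we have $\|f\chi\|_K\le1$, so $(1-\varepsilon)|f(a)|\le1$. Hence $a\in p(L)$. If $f(a)=0$, we also get $(1-\varepsilon)|f(b)|\le c_K(a,b)$, and $(1-\varepsilon)|Df|\le|D(f\chi)|\le\|D\|$ for every bounded point derivation $D$ at $a$. The inequality $c_K\le c_L$ is trivial. ∎

**2.4 Corollary.** *Let $f$ be a polynomial and $\lambda\in\mathbb C$, with $f(K)\cup\{\lambda\}$ contained in $\mathbb T$ or in $\mathbb R$. Put $L:=K\cap\{f=\lambda\}$ and $S:=p(K)\cap\{f=\lambda\}$. Then $S=p(L)$, this set is a union of Gleason parts of $p(K)$, and the conclusions of 2.3 hold.*

**Proof.** Use the powers $\chi_n$ of $(1+\bar\lambda f)/2$, respectively of $1-\delta(f-\lambda)^2$ with $\delta>0$ small. They have norm at most $1$, equal $1$ on $S$, and tend to $0$ locally uniformly on $p(K)\setminus S$. For $b\notin S$, the functions $\chi_n-\chi_n(b)$ show that $c_K(b,\cdot)=1$ on $S$. ∎

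## 3. Hulls over a cylinder

Consider in $\mathbb C^2$, with coordinates $(z,w)$, the totally real cylinder
$$Z:=\{(z,zt): z\in\mathbb T,\ -1\le t\le1\}.$$
For compact $Y\subset Z$ put $E(Y):=p(Y)\cap\{|z|<1\}$. By 2.4 we have $p(Y)=Y\cup E(Y)$. We use throughout the functions
$$t:=w/z,\qquad \xi:=i\,\frac{1-z}{1+z}.$$
The second maps the unit disc onto the upper half plane and sends $z=1$ to $\xi=0$.

**3.1 Definition.** A polynomial $P(z,w)$, monic of degree $d\ge1$ in $w$, is *admissible* if for every $z\in\mathbb T$ the polynomial $t\mapsto P(z,zt)$ has $d$ distinct roots $\tau_1<\dots<\tau_d$ in $(-1,1)$. We put $\tau_0:=-2$ and $\tau_{d+1}:=2$.

The roots are real-analytic functions on $\mathbb T$, which we write in whichever coordinate is in use. The function $P/z^d=\prod(t-\tau_i)$ is real on $Z$.

**3.2 Lemma.** *Let $P$ be admissible of degree $d$, let $\delta>0$, and suppose that $|P|\le2^{-d}\delta$ on $E(Y)\cap\{|z|=1/2\}$. Then $|P|\le4\delta$ on $E(Y)$.*

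**Proof.** For $|z|\le1/2$ this follows from 2.1. On $C:=p(Y)\cap\{|z|\ge1/2\}$ consider $f:=P/z^d$. Applying 2.1 to $e^{\pm if}$ gives $|\operatorname{Im}f|\le\delta$ on $C$.

Suppose that $c:=\operatorname{Re}f(a)$ satisfies $|c|\ge3\delta$ at some $a\in C\cap E(Y)$. The function $z^{-1}\exp(-n(f-c)^2)$ has modulus at most $1$ on $Y$, and at most $2e^{-3n\delta^2}$ on $C\cap\{|z|=1/2\}$. At $a$ its modulus is at least $1/|z(a)|>1$. For large $n$ this contradicts 2.1. Hence $|P|\le|f|\le4\delta$ on $C\cap E(Y)$. ∎

The main result of this section says that a sequence of slits, accumulating over the single point $z=1$, can confine the hull to an algebraic curve. The slits may be arbitrarily sparse.

**3.3 Proposition.** *Let $P$ be admissible of degree $d$ and let $Y\subset Z$ be compact. Suppose that for every $i\in\{0,\dots,d\}$ and every $m\ge1$ there are arbitrarily small $x>0$ such that $Y$ has no point with*
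$$\xi=x,\qquad \tau_i(x)+x^m\le t\le\tau_{i+1}(x)-x^m .$$
*Then $P$ vanishes on $E(Y)$.*

The proof will be given in 3.7. For $0<r\le1/2$ put $\Delta_r:=\{\xi:|\xi|<r,\ \operatorname{Im}\xi>0\}$.

**3.4 Definition.** A bounded, relatively closed set $\Sigma\subset\Delta_r\times\mathbb C$ is a *real set* over $\Delta_r$ if the following hold.

(i) Every $(\xi,v)\in\overline\Sigma$ with $\xi\in\mathbb R\setminus\{0\}$ has $v\in\mathbb R$.

(ii) If $Q\subset\Delta_r$ is compact and $f$ is holomorphic near $\Sigma\cap\{\xi\in Q\}$, then the maximum of $\operatorname{Re}f$ on this set is attained over $\partial Q$.

These properties pass to smaller $r$ and to subsets that are open and closed in $\Sigma$. They are also preserved by the substitution $v\mapsto(v-\tau(\xi))/\xi^m$, with $\tau$ holomorphic near $\{|\xi|\le r\}$ and real on $\mathbb R$, provided the image is bounded.

**3.5 Remark.** Let $u$ be the real part of a holomorphic function on $\Delta_r\times\mathbb C$. Suppose that $u$ is bounded above on $\Sigma$, and that $\limsup u\le0$ along $\Sigma$ at every point of $\overline\Sigma\setminus\Sigma$ with $\xi\ne0$. Then $u\le0$ on $\Sigma$. To see this, apply (ii) to $u+\varepsilon\log|\xi|$, let $Q$ exhaust $\Delta_r$, and let $\varepsilon\to0$.

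**3.6 Lemma.** *Let $\Sigma$ be a real set over $\Delta_r$ on which $|v|\le R$. There is a constant $C=C(r,R)$ such that the following hold for all $(\xi,v)\in\Sigma$ with $|\xi|<r/2$.*

(i) $|\operatorname{Im}v|\le C\operatorname{Im}\xi$.

(ii) *If $0<x\le r/4$, $c\in[-R,R]$, $0<\delta\le R$, and $\overline\Sigma$ does not meet $\{x\}\times[c-\delta,c+\delta]$, then*
$$|v-c|\ge\delta-C|\xi-x|.$$

**Proof.** Put $y:=\operatorname{Im}\xi$, and let $\varpi$ be the harmonic measure in $\Delta_r$ of the circular part of the boundary. By 3.5 we have $|\operatorname{Im}v|\le R\varpi(\xi)$. By reflection, $R\varpi\le C_1y$ for $|\xi|\le r/2$. This gives (i).

For (ii) put $\zeta:=\xi-x$ and $f:=((v-c)^2-\delta^2)/\zeta$. On the part of $\Sigma$ over $\Delta_{r/2}$ we have
$$\frac{|\zeta|^2}{y}\operatorname{Im}f=\delta^2-\operatorname{Re}\big((v-c)^2\big)+\theta,\qquad \theta:=\frac{\operatorname{Re}\zeta}{y}\operatorname{Im}\big((v-c)^2\big),\tag{$*$}$$
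and $|\theta|\le2C_1|v-c||\zeta|$ by (i). Hence $\operatorname{Im}f\le C_2y$ wherever $|\zeta|\ge r/8$, with $C_2=C_2(r,R)>0$.

As $\xi\to x$, all limit values of $v$ are real and satisfy $|v-c|>\delta$. So $(*)$ shows that $\operatorname{Im}f<0$ for $\xi$ near $x$. Over all other real $\xi\neq0$, the function $\operatorname{Im}f$ tends to $0$. Now 3.5 gives $\operatorname{Im}f\le C_2y$ over all of $\Delta_{r/2}$. Inserting this in $(*)$ we obtain
$$\delta^2\le|v-c|^2+2C_1|v-c||\zeta|+C_2|\zeta|^2\le\big(|v-c|+C|\zeta|\big)^2$$
with $C:=\max(C_1,\sqrt{C_2})$. ∎

**3.7 Proof of Proposition 3.3.** In the coordinates $(\xi,t)$, the part of $E(Y)$ over $\Delta_{1/2}$ is a real set $\Sigma$ with $|t|\le3$, by 2.1. Apply 3.6(ii) to the slits with $m=1$ and let $x\to0$. It follows that $\overline\Sigma$ has no point with $\xi=0$ and $\tau_i(0)<t<\tau_{i+1}(0)$, for $0\le i\le d$. The points of $\overline\Sigma$ over $\xi=0$ lie in $Y$, so they satisfy $t\in\{\tau_1(0),\dots,\tau_d(0)\}$.

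Choose $r$ so small that the $\tau_i$ extend holomorphically beyond $|\xi|\le r$, and that the part of $\Sigma$ over $\Delta_r$ splits into real sets $\Sigma_1,\dots,\Sigma_d$, possibly empty, with $t\to\tau_i(0)$ on $\Sigma_i$ as $\xi\to0$. Fix $i$ and put
$$v_m:=(t-\tau_i(\xi))/\xi^m .$$

We claim that every $v_m$ is bounded on $\Sigma_i$. This is clear for $m=0$. Suppose that $|v_m|\le R$. Then $\Sigma_i$ is a real set in the coordinates $(\xi,v_m)$.

Use the slits with exponent $m+1$ above and below $\tau_i$. Since $t\to\tau_i(0)$ on $\Sigma_i$, there are arbitrarily small $x>0$ such that $v_m<x$ at all points of $\overline\Sigma_i$ over $x$. Likewise there are arbitrarily small $x>0$ with $v_m>-x$ at all such points. Apply 3.6(ii) with $0<\delta<|c|\le R$, and let first $x\to0$ and then $\delta\to|c|$. For $|\xi|<r/2$ this gives
$$|v_m-c|\ge|c|-C|\xi|\qquad\text{for all }c\in[-R,R].$$
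Choosing $c=\operatorname{Re}v_m$ and using 3.6(i), we get
$$|\operatorname{Re}v_m|\le|\operatorname{Im}v_m|+C|\xi|\le2C|\xi|.$$
Thus $v_{m+1}$ is bounded, and the claim follows.

Let $R_0$ be a bound for $|v_0|$. By 3.5 we have $|\operatorname{Im}v_m|\le R_0r^{-m}$ on $\Sigma_i$. At each point of $\Sigma_i$, the sequence $\operatorname{Im}\big(v_0\,(r/\xi)^m\big)$ is therefore bounded. Since $r/\xi$ is not real, two consecutive terms control $|v_0|\,|r/\xi|^m$. Since $|r/\xi|>1$, this forces $v_0=0$. Hence $P$ vanishes on the part of $E(Y)$ over $\Delta_r$.

Now let $a\in E(Y)$ be arbitrary. Choose $\varrho$ with $|z(a)|<\varrho<1$ such that the circle $|z|=\varrho$ contains an open arc on which $\xi\in\Delta_r$. By Runge's theorem there is a polynomial $g(z)$ with $g(z(a))=1$ and $|g|\le1/2$ on the complementary arc. Theorem 2.1, applied to $g^nP$ on $p(Y)\cap\{|z|\le\varrho\}$, gives $|P(a)|\le2^{-n}\|P\|_Y$ for all $n$. ∎

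## 4. A construction with sparse holes

We parametrize the open upper half of $\mathbb T$ by $s\in\mathbb R$, where
$$\xi=e^{-s},\qquad z=\tanh s+i/\cosh s .$$
Note that $|dz/ds|\le1$. Fix positive integers $n_1<n_2<\cdots$ and an open set $W\subset\mathbb R$ with
$$\{n_1,n_2,\dots\}\subset W\subset\bigcup_j\,(n_j-\tfrac12,\,n_j+\tfrac12),\tag{4.1}$$
and put $\eta_j:=e^{-jn_j}$. For continuous $\alpha,\beta:\mathbb R\to\mathbb R$, let $Y(\alpha,\beta)$ be the compact set obtained by removing from $Z$ all points over the open upper half circle with
$$s\in W,\qquad \alpha(s)+|\sin\pi s|<t<\beta(s)-|\sin\pi s|.\tag{4.2}$$

**4.3 Theorem.** *There are numbers $a_j,b_j\in[-2,2]$ and admissible polynomials $P_k$ with the following property. Let $\alpha,\beta$ be $1$-Lipschitz, with $|\alpha(n_j)-a_j|\le\eta_j$ and $|\beta(n_j)-b_j|\le\eta_j$ for all $j$. Put*
$$Y:=Y(\alpha,\beta),\qquad V_k:=\{P_k=0,\ |z|\le1\},\qquad bV_k:=V_k\cap\{|z|=1\}.$$
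*Then:*

(i) *Every neighbourhood of $Y$ contains almost all $bV_k$.*

(ii) *$E(Y)$ is non-empty, and each of its points is the limit of a sequence of points $x_k\in V_k$.*

(iii) *$c_Y(a,b)=1$ for all distinct $a,b\in E(Y)$, and $\mathcal P(Y)$ has no non-zero bounded point derivation at any point of $E(Y)$.*

**Proof.** Once $a_j,b_j$ are chosen, define open subsets of $Z$ by
$$\begin{aligned}H_j^+&:=\{|s-n_j|<\tfrac12,\ \ a_j-\eta_j+|s-n_j|<t<b_j+\eta_j-|s-n_j|\},\\ H_j^-&:=\{|s-n_j|<\tfrac12,\ s\in W,\ \ a_j+\eta_j+5|s-n_j|<t<b_j-\eta_j-5|s-n_j|\}.\end{aligned}$$
For $|s-n_j|<1/2$ we have $2|s-n_j|\le|\sin\pi s|\le\pi|s-n_j|$. Hence, for all permitted $\alpha,\beta$, the part of (4.2) with $|s-n_j|<1/2$ contains $H_j^-$ and is contained in $H_j^+$. Put
$$Y^J:=Z\setminus\bigcup_{j\le J}H_j^-\ \supset\ Y .$$

*The polynomials.* Let $f_0,f_1,\dots$ be a sequence in $\mathbb Q(i)[z,w]$ in which every element occurs infinitely often and $\deg f_k<2^k$. Write $e=e_k:=2^{k+1}$. On $Z$ we have $\bar z=1/z$ and $\bar w=w/z^2$. So $z^e\bar f_k$ agrees on $Z$ with a polynomial $\tilde f_k$, which has the same degree in $w$ as $f_k$. Put $P_0:=w$ and
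$$P_{k+1}:=P_k^2-\varepsilon_k\big((z^e+f_k)(1+\tilde f_k)+2^{-k}z^e\big),\tag{4.4}$$
with $\varepsilon_k>0$ still to be chosen. Then $P_k$ is monic of degree $2^k$ in $w$.

We choose inductively the $\varepsilon_k$, integers $0=J_0<J_1<\cdots$, and the numbers $a_j,b_j$ for $j\le J_k$, so that:

(a) $P_k$ is admissible, and the derivatives of its roots with respect to arc length on $\mathbb T$ have modulus less than $1$.

(b) For $j\le J_k$, no root of $P_k$ at $s=n_j$ lies in the possibly empty interval $[a_j-\eta_j,\,b_j+\eta_j]$.

(c) For $k\ge1$ we have $|P_k|\le\min(2^{1-k}\varepsilon_{k-1},\,k^{-2^k})$ on $E(Y^{J_k})$.

These conditions hold for $k=0$. Assume them for $k$. For $z\in\mathbb T$ and real $t$, the equation $P_{k+1}(z,zt)=0$ reads
$$\prod_i(t-\tau_i(z))=\pm\sqrt{\varepsilon_k}\,\big(|z^e+f_k(z,zt)|^2+2^{-k}\big)^{1/2},$$
where the $\tau_i$ are the roots of $P_k$. By the implicit function theorem, for small $\varepsilon_k$ each $\tau_i$ gives two distinct solutions, one for each sign. Both tend to $\tau_i$ in $C^1(\mathbb T)$ as $\varepsilon_k\to0$. We may therefore fix $\varepsilon_k$ so that $P_{k+1}$ satisfies (a), and satisfies (b) for $j\le J_k$.

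Now let $\tau_i$ denote the roots of $P_{k+1}$. For *all* $j>J_k$ put provisionally
$$a_j:=\tau_i(n_j)+2\eta_j,\qquad b_j:=\tau_{i+1}(n_j)-2\eta_j,$$
where $i\in\{0,\dots,e\}$ and $i\equiv j \pmod{e+1}$. Then $P_{k+1}$ satisfies (b) for these $j$ too.

Over $\xi=x:=e^{-n_j}$, the set $H_j^-$ contains all points of $Z$ with $\tau_i+3x^j<t<\tau_{i+1}-3x^j$. By Proposition 3.3, $P_{k+1}$ vanishes on $E(\bigcap_JY^J)$. By semicontinuity of hulls, its maximum modulus on $p(Y^J)\cap\{|z|=1/2\}$ tends to $0$ as $J\to\infty$. Lemma 3.2 now provides $J_{k+1}>J_k$ for which (c) holds. We keep $a_j,b_j$ for $j\le J_{k+1}$ and discard the others. This completes the induction.

*Proof of* (i) *and* (ii). By (a), the roots of $P_k$ are $1$-Lipschitz in $s$. Together with (b), this shows that $bV_k$ misses $H_j^+$ for $j\le J_k$. So every point of $Z\setminus Y$ has a neighbourhood that is missed by almost all $bV_k$, which proves (i).

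We have $V_k\subset p(bV_k)$, and $V_k$ meets $\{z=0\}$. By semicontinuity $p(Y)$ meets $\{z=0\}$ as well. By (c), every $(z,w)\in E(Y)$ is within $1/k$ of a zero of the monic polynomial $P_k(z,\cdot)$. This proves (ii).

*Proof of* (iii). Put $E:=E(Y)$ and $L:=\overline E\cap Y$. By 2.2, every continuous function on $p(Y)$ that equals $1$ on $\overline E$ belongs to $\mathcal P(Y)$. So Lemma 2.3 applies with $S=E$, and it suffices to prove (iii) for $\mathcal P(L)$. All norms below are taken on $L$.

Let $f\in\mathbb Q(i)[z,w]$ with $\|f\|<1$, and let $k\to\infty$ through the indices with $f_k=f$. Since $\|\tilde f_k\|=\|f\|$, the inverses of $1+\tilde f_k$ exist in $\mathcal P(L)$ and are uniformly bounded. Put
$$I_k:=\frac{z^e+f}{1+\tilde f_k},\qquad G_k:=\frac{P_k}{\sqrt{\varepsilon_k}\,(1+\tilde f_k)} .$$
On $L$ we have $|I_k|=1$. By (4.4) and by (c) for $k+1$, we have $\|G_k^2-I_k\|\to0$. In particular $\|G_k\|\to1$.

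Both $z^e$ and $\tilde f_k$ are fixed polynomials multiplied by increasing powers of $z$. At each point of $E$, their values therefore tend to $0$, and so do their images under any point derivation. Consequently
$$G_k(a)^2\to f(a),\qquad 2G_k(a)\,DG_k\to Df$$
for every $a\in E$ and every bounded point derivation $D$ at $a$.

Let $a,b\in E$ be distinct, and put $c:=c_L(a,b)\in(0,1]$. Testing $c$ on $G_k-G_k(a)$, and using $|DG_k|\le\|D\|\,\|G_k\|$, we obtain
$$|f(b)|^{1/2}-|f(a)|^{1/2}\le c\,\big(1+|f(a)|^{1/2}\big),\qquad |Df|\le2\|D\|\,|f(a)|^{1/2}.$$
By density these inequalities hold for all $f\in\mathcal P(L)$ with $\|f\|\le1$. Restricting to $f(a)=0$ gives $\sqrt c\le c$ and $Df=0$. Thus $c=1$ and $D=0$. ∎

## 5. Semialgebraic sets derived from logarithmic spirals

We first show that the data $W,\alpha,\beta$ of section 4 can be expressed by four sine functions.

**5.1 Lemma.** *There are $\omega\in(0,1)$ and integers $n_j$, with $n_1\ge1000$ and $n_{j+1}\ge8\pi n_je^{jn_j}$, such that (4.1) holds for*
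$$W:=\Big\{s\in\mathbb R:\ \sin^2\pi s+\sin^2\pi\omega s<\frac{\tanh s-\tanh100}{\cosh^2s}\Big\}.$$

**Proof.** We construct $\omega$ as a continued fraction $[0;c_1,c_2,\dots]$ with convergents $p_m/q_m$. Recall from [13] that $q_{m+1}=c_{m+1}q_m+q_{m-1}$, that
$$\frac1{2q_{m+1}}<|q_m\omega-p_m|<\frac1{q_{m+1}},$$
and that every fraction $p/n$ with $|n\omega-p|<1/(2n)$ equals a convergent.

Put $c_{m+1}:=\lceil e^{3q_m/2}\rceil$ for $m$ in a sequence $m_1<m_2<\cdots$, and $c_{m+1}:=1$ otherwise. Choose the $m_j$ successively so large that $n_j:=q_{m_j}$ has the required growth. Then
$$\sin^2\pi\omega n_j\le\pi^2e^{-3n_j}<e^{-200}e^{-2n_j}\le\frac{\tanh n_j-\tanh100}{\cosh^2n_j},$$
so $n_j\in W$.

Conversely, let $s\in W$ and let $n$ be a nearest integer. Then $s>100$, and both sines have modulus less than $2e^{-s}$. Hence $|s-n|<e^{-s}$ and $\langle\omega s\rangle<e^{-s}$, which gives
$$\langle n\omega\rangle<2e^{-s}<e^{-0.9n}<1/(2n).$$
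So $n=lq_m$ for some integers $l\ge1$ and $m$, and $\langle n\omega\rangle=l\,|q_m\omega-p_m|$. It follows that $e^{0.9n}<2q_{m+1}\le2n(c_{m+1}+1)$.

If $n$ is none of the $n_j$, then $c_{m+1}=1$ or $q_m\le n/2$. In both cases we get $e^{0.9n}<2n(e^{0.75n}+2)$, which is false for $n\ge100$. ∎

**5.2 Lemma.** *For every sequence $a_j\in[-2,2]$ there is $\nu\in[0,1/2]$ with $|2\sin\nu n_j-a_j|\le\eta_j$ for all $j$.*

**Proof.** Write $a_j=2\sin2\pi\theta_j$. Choose successively $\delta_j\in[0,1/n_j)$ with $(\delta_1+\dots+\delta_j)n_j\equiv\theta_j \pmod 1$, and put $\nu:=2\pi\sum\delta_j\le4\pi/n_1$. The error at $n_j$ is at most $4\pi n_j\sum_{i>j}\delta_i\le8\pi n_j/n_{j+1}\le\eta_j$. ∎

Apply Theorem 4.3 to the data of 5.1. By 5.2 we may take $\alpha(s)=2\sin\omega_3s$ and $\beta(s)=2\sin\omega_4s$ for suitable $\omega_3,\omega_4$. We fix the resulting set $Y$, and put $\omega_1:=\pi$, $\omega_2:=\pi\omega$. With $S_k=\sin\omega_ks$, condition (4.2) says that the five real polynomials
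$$\begin{gathered}F_1:=S_1^2+S_2^2-(\operatorname{Re}z-\tanh100)(\operatorname{Im}z)^2,\\ F_{2},F_3:=2S_3-t\pm S_1,\qquad F_{4},F_5:=t-2S_4\pm S_1\end{gathered}\tag{5.3}$$
are all negative.

We now replace the sines by independent variables. Put
$$\rho(z):=\frac{z^2-1}{2i},\qquad \lambda_k:=e^{\pi\omega_k/2},\qquad g_k(z):=\exp(-i\omega_k\log\xi)\quad(0\le\arg\xi\le\pi).$$
On $\mathbb T$ we have $\rho=z\operatorname{Im}z$. The functions $g_k^{\pm1}$ are bounded and holomorphic in the disc, and continuous up to $\mathbb T\setminus\{\pm1\}$. Moreover $g_k(0)=\lambda_k$, $g_k=e^{i\omega_ks}$ on the upper half circle, and $|g_k|=\lambda_k^2$ on the lower one.

Use coordinates $(z,w,u_1,v_1,\dots,u_4,v_4)$ on $\mathbb C^{10}$, and write
$$U_k:=zu_k+\lambda_k\rho,\qquad S_k:=\frac{U_k-v_k}{2i\rho}.\tag{5.4}$$
Let $X_0$ be the set of all points with $(z,w)\in Z$ and $U_kv_k=\rho^2$ for all $k$ that satisfy one of the following two conditions:

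$(+)$ $\operatorname{Im}z\ge0$ and $\bar zU_k=z\bar v_k$ for all $k$; if $\operatorname{Im}z>0$, then also $F_l\ge0$ for at least one $l$.

$(-)$ $\operatorname{Im}z\le0$ and $\bar zU_k=\lambda_k^4\,z\bar v_k$ for all $k$.

For $z=\pm1$ the equations mean $u_k=v_k=0$. For $z\ne\pm1$ they mean
$$U_k=\rho\gamma_k,\qquad v_k=\rho/\gamma_k,\qquad |\gamma_k|=|g_k(z)|.$$
In case $(+)$ we then have $S_k=\operatorname{Im}\gamma_k$, so the $F_l$ are real. Thus $X_0$ is compact and semialgebraic. Its fibre over each $z\in\mathbb T$ lies in a totally real affine subspace.

Define a map $\Gamma$ from $\{(z,w):|z|\le1\}$ to $\mathbb C^{10}$ by keeping $z,w$ and setting
$$u_k=\rho\,(g_k-\lambda_k)/z,\qquad v_k=\rho/g_k .$$
These functions of $z$ belong to the disc algebra. Hence $p(\Gamma(Y))=\Gamma(p(Y))$, and $\Gamma$ identifies $\mathcal P(\Gamma(Y))$ isometrically with $\mathcal P(Y)$. By (5.3) we have $X_0\cap\Gamma(Z)=\Gamma(Y)$.

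The phases of the $\gamma_k$ are not prescribed on $X_0$. The next theorem shows that the hull selects them.

**5.5 Theorem.** *The compact semialgebraic set $X_0\subset\mathbb C^{10}$ satisfies*
$$p(X_0)=X_0\cup\Gamma(E(Y))\ne X_0 .$$
*Every Gleason part of $p(X_0)$ is a single point, and $\mathcal P(X_0)$ has no non-zero bounded point derivation.*

**Proof.** Over $|z|=1$ all assertions follow from 2.4. Put $E_0:=p(X_0)\cap\{|z|<1\}$.

Define $\rho^\varepsilon$, for $\varepsilon>0$, by a fixed logarithm of $\rho$ in the disc. It belongs to the disc algebra and has modulus at most $1$. Let $\mathcal A$ be the set of all functions $f$ on $p(X_0)\setminus\{z=\pm1\}$ such that $\rho^\varepsilon f$, extended by $0$, belongs to $\mathcal P(X_0)$ for every $\varepsilon>0$. This is an algebra containing $\mathcal P(X_0)$. Letting $\varepsilon\to0$ we see that
$$|f(a)|\le\sup_{X_0\setminus\{z=\pm1\}}|f|\qquad\text{for }f\in\mathcal A,\ a\in E_0.\tag{5.6}$$

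Let $G=\rho g_k^{\pm1}$, and let $N\in\mathcal P(X_0)$ be such that $N/G$ is bounded on $X_0\setminus\{z=\pm1\}$. Then $N/G\in\mathcal A$. Indeed, $G(z)/G(rz)$ is bounded uniformly in $r<1$, and tends to $1$ locally uniformly off $z=\pm1$ as $r\to1$. So the functions $\rho^\varepsilon N/G(rz)\in\mathcal P(X_0)$ converge to $\rho^\varepsilon N/G$, uniformly on $X_0$ and pointwise on the hull.

In particular, $\mathcal A$ contains
$$h_k:=\frac{U_k}{\rho g_k},\qquad \frac1{h_k}=\frac{v_k}{\rho g_k^{-1}},\qquad \frac{h_k-1}{z}=\frac{u_k-\rho(g_k-\lambda_k)/z}{\rho g_k}.$$
Here we used that $U_kv_k=\rho^2$ persists on the hull. On $X_0\setminus\{z=\pm1\}$ we have $|h_k|=1$. By (5.6), applied to $h_k$ and $1/h_k$, the same holds on $E_0$.

We claim that $h_k=1$ on $E_0$. Suppose that $\mu:=h_k(a)\ne1$, and put
$$\psi_n(\zeta):=\Big(\frac{1+\bar\mu\zeta}2\Big)^n-\Big(\frac{1+\bar\mu}2\Big)^n.$$
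Since $\psi_n(1)=0$, the function $\psi_n(h_k)/z$ belongs to $\mathcal A$. So (5.6) gives $|\psi_n(\mu)|\le|z(a)|\,\|\psi_n\|_{\mathbb T}$. In the limit we get $1\le|z(a)|$, a contradiction.

Now consider
$$\chi:=\rho^\varepsilon\prod_{k=1}^4\Big(\frac{1+h_k}2\Big)^n\in\mathcal P(X_0).$$
It has norm at most $1$. On $E_0$ it equals $\rho^\varepsilon$, which tends to $1$ pointwise as $\varepsilon\to0$. At every point of $X_0\setminus\Gamma(Y)$ we have $z\ne\pm1$ and $h_k\ne1$ for some $k$. Hence $\chi\to0$ uniformly on compact subsets of $X_0\setminus\Gamma(Y)$ as $n\to\infty$.

Lemma 2.3 therefore applies with $L=\Gamma(Y)$ and $S=E_0$. It gives $E_0=\Gamma(E(Y))$ and reduces the remaining assertions to 4.3(ii) and (iii). ∎

## 6. Real algebraic manifolds

We can now state the main result.

**6.1 Theorem.** *For every $d\ge34$ there is a nonsingular real algebraic set $M\subset\mathbb C^{d+1}$, diffeomorphic to the sphere $S^d$, with the following properties.*

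(i) $r(M)=p(M)\ne M$.

(ii) *Every Gleason part of $p(M)$ has at most $128$ points. In particular, $p(M)$ contains no analytic disc.*

The proof will be given in 6.4. We first remove the inequalities from the definition of $X_0$. The auxiliary variables used for this must extend over the hull, so we define them by holomorphic equations.

**6.2 Proposition.** *There are a complex algebraic set $\mathcal V\subset\mathbb C^{17}$ and a finite coordinate projection $\sigma:\mathcal V\to\mathbb C^{10}$ of degree $128$ such that $X:=\sigma^{-1}(X_0)$ is a compact real algebraic set and $p(X)=\sigma^{-1}(p(X_0))$. Every Gleason part of $p(X)$ lies in a fibre of $\sigma$.*

**Proof.** In (5.3) substitute $(z^2+1)/(2z)$, $\rho/z$ and $w/z$ for $\operatorname{Re}z$, $\operatorname{Im}z$ and $t$, and substitute (5.4) for the $S_k$. Since $\deg F_l\le3$, the product $\Phi_l:=(z\rho)^4F_l$ becomes a holomorphic polynomial divisible by $\rho$. Define $\mathcal V\subset\mathbb C^{10}\times\mathbb C^7$ by
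$$q_l^2=\Phi_l\quad(1\le l\le5),\qquad q_6^2=z\rho,\qquad q_7^2=z^2-w^2 .$$
For $z\in\mathbb T$ these equations give
$$(\bar z^4q_l)^2=(\operatorname{Im}z)^4F_l,\qquad(\bar zq_6)^2=\operatorname{Im}z,\qquad(\bar zq_7)^2=1-t^2,$$
where the first means $q_l=0$ if $z=\pm1$. Hence $X$ is the subset of $\mathcal V$ on which $|z|^2=1$, $\bar zw\in\mathbb R$, $\bar zq_7\in\mathbb R$ and $U_kv_k=\rho^2$ for all $k$, and on which one of the following two systems holds:
$$\begin{aligned}&\operatorname{Im}(\bar zq_6)=0,\qquad \bar zU_k=z\bar v_k\ \ (1\le k\le 4),\qquad \prod_{l=1}^5\operatorname{Im}(\bar z^4q_l)=0;\\ &\operatorname{Re}(\bar zq_6)=0,\qquad \bar zU_k=\lambda_k^4\,z\bar v_k\ \ (1\le k\le 4).\end{aligned}$$
So $X$ is real algebraic. It is compact because $\sigma$ is proper.

Clearly $p(X)\subset\sigma^{-1}(p(X_0))$. Conversely, let $f$ be a polynomial on $\mathbb C^{17}$. The $j$-th elementary symmetric function of the $128$ values $f(x,\pm q_1,\dots,\pm q_7)$ is a polynomial in $x\in\mathbb C^{10}$. It is bounded by $\binom{128}{j}\|f\|_X^j$ on $X_0$, hence also on $p(X_0)$. Therefore $|f|\le C\|f\|_X$ on $\sigma^{-1}(p(X_0))$, with an absolute constant $C$. Applying this to the powers of $f$, we may take $C=1$.

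The last assertion follows from 5.5, since $\sigma$ maps parts into parts. ∎

The next lemma is a version at infinity of a well-known argument of Milnor [14].

**6.3 Lemma.** *Let $\Psi$ be a real polynomial on $\mathbb R^{d+1}$ with $\Psi(x)\to+\infty$ as $|x|\to\infty$. Then all sufficiently high level sets of $\Psi$ are regular and diffeomorphic to $S^d$.*

**Proof.** The semialgebraic set of all $x$ with $\nabla\Psi(x)=-\lambda x$ for some $\lambda\ge0$ is bounded. Otherwise the curve selection lemma [5] would give a curve tending to infinity along which $|x|$ increases and $\Psi$ does not.

So outside a ball, the bounded vector field $\nabla\Psi/|\nabla\Psi|+x/|x|$ is defined, and both $\Psi$ and $|x|$ have positive derivative along it. The trajectories starting on a large sphere fill its exterior and tend to infinity. Each meets a sufficiently high level set exactly once, and transversally. This defines the diffeomorphism. ∎

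**6.4 Proof of Theorem 6.1.** Write the points of $\mathbb C^{17}\times\mathbb R^{d-34}$ as $x=(x',x'')$. Let $G\ge0$ be a real polynomial on this space with zero set $X\times\{0\}$. By the Łojasiewicz inequality [5], after multiplying $G$ by a power of $1+|x|^2$ we may assume that $G(x)\to\infty$ as $|x|\to\infty$. For large $c>0$, Lemma 6.3 shows that
$$M:=\big\{\big(x',x'',h,(h-c)\overline{x'}\,\big):\ x'\in\mathbb C^{17},\ x''\in\mathbb R^{d-34},\ h\in\mathbb R,\ G(x)+h^2=c^2\big\}$$
is a nonsingular real algebraic subset of $\mathbb C^{d+1}$ diffeomorphic to $S^d$.

The coordinate $h$ is real on $M$, hence on $p(M)$. The level set $M\cap\{h=c\}$ is $\iota(X)$, where $\iota(x'):=(x',0,c,0)$. Every other level set lies in a totally real affine subspace. By 2.4, 5.5 and 6.2,
$$p(M)\setminus M=\iota\big(\sigma^{-1}\Gamma(E(Y))\big)\ne\emptyset,$$
and every Gleason part of $p(M)$ is a point or the image of a part of $p(X)$. This proves (ii).

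It remains to show that a polynomial $f$ without zeros on $M$ has no zeros on $p(M)$. Since $M$ is simply connected, it has a neighbourhood $N$ on which $f$ has a continuous logarithm and $|f|\ge\delta$ for some $\delta>0$.

With the curves $V_k$ of Theorem 4.3, put $C_k:=\iota(\sigma^{-1}\Gamma(V_k))$. This set is obtained from the closed $z$-disc by successively solving monic equations. Its fibres, counted with multiplicity, have $2^{k+7}$ points and depend continuously on $z$. Over the open disc it is a one-dimensional analytic set.

By 4.3(i), the part of $C_k$ over $\mathbb T$ lies in $N$ for large $k$. The product of the values of $f$ over a fibre is a function of $z$ in the disc algebra. Summing the logarithms of these values gives it a continuous logarithm on $\mathbb T$. By the argument principle it has no zeros, so $f$ has no zeros on $C_k$. The maximum principle for $1/f$ now gives $|f|\ge\delta$ on $C_k$.

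By 4.3(ii) and the continuity of the fibres of $\sigma$, every point of $p(M)\setminus M$ is a limit of points of the $C_k$. Hence $|f|\ge\delta$ on $p(M)$, and $r(M)=p(M)$. ∎

**6.5 Remark.** The equations of $X$ are explicit, and the entire infinite construction of section 4 is stored in the real coefficients $\lambda_2,\lambda_3,\lambda_4$. We have not tried to minimize the dimensions. The manifold $M$ has complex tangents along $\iota(X)$. The proof does not decide whether a real algebraic example can be totally real, or can be defined over $\mathbb Q$.
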